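# Stable collapse for the focusing Schrödinger–Debye system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Debye relaxation does not arrest self-focusing. In three dimensions, solutions of every positive mass can blow up in finite time. The blow-up is stable under even perturbations in the energy space, and we determine its rate. In two dimensions, for every mass above that of the ground state, there are solutions that collapse in infinite time at an exponential rate. Near the critical mass this holds on an open set of data with no symmetry.

## 1. Introduction

The focusing Schrödinger–Debye system is $iu_t+\frac12\Delta u=uv$, $\mu v_t+v=-|u|^2$, with $\mu>0$. Rescaling and putting $w=-v$ reduces it to

$$iu_t+\Delta u+wu=0,\qquad w_t+w=|u|^2,\qquad x\in\mathbb R^d. \tag{1}$$

The central question about this model, posed by Fibich and Papanicolaou [5], is whether the delay arrests the collapse of the cubic Schrödinger equation.

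**Previous results.**

- Besse and Bidégaray [1] observed self-focusing numerically for $d=2$. For a related model, Zakharov, Mastryukov and Synakh [13] argued that relaxation postpones the focus to infinite time.
- Corcho, Oliveira and Silva [2] proved local well-posedness in $H^1\times L^2$ for $d=2,3$, and global well-posedness for $d=2$. They left open the possibility of blow-up at infinity.
- Corcho and Silva [3] proved global existence for $d=3$ under a mass–energy smallness condition, and stated the problem for arbitrary data as open. For $d=4$ they proved an alternative between blow-up and unboundedness of high Sobolev norms as $\mu\to0$.
- Correia and Oliveira [4] proved small-data scattering for $d=2,3,4$.

To my knowledge, no solution of (1) was known to be unbounded in $H^1\times L^2$.

**New results.** Throughout, $d\in\{2,3\}$. Let $Q$ be the positive radial $H^1$ solution of $-\Delta Q+Q=Q^3$, and let $M_Q=\|Q\|_2^2$. Every positive $H^1$ solution is a translate of $Q$ (Gidas–Ni–Nirenberg and Kwong [8]). With $Q_\Lambda=\Lambda Q(\Lambda\,\cdot)$, the pair $(e^{i\Lambda^2t}Q_\Lambda,Q_\Lambda^2)$ solves (1).

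Let $X$ be the real space $L^2\cap L^{(d+1)/2}$, so that $X=L^2$ when $d=3$. A function is *even* if $f(-x)=f(x)$.

**Theorem 1.** Given $\beta_0>1$ and $\theta\in(0,1)$, there are $\eta,c,C>0$ with the following property. Let $\beta\ge\beta_0$ and $\Lambda\ge\beta/\eta$. Let $(u_0,w_0)\in H^1\times X$ be even, with

$$\big\|(\beta\Lambda)^{-1}u_0(\cdot/\Lambda)-Q\big\|_{H^1}+\big\|\Lambda^{-2}w_0(\cdot/\Lambda)-Q^2\big\|_X<\eta. \tag{2}$$

Put $M=\|u_0\|_2^2$ and let $[0,T)$ be the maximal interval of existence. There is a function $\lambda(t)>0$ such that

$$\|\nabla u(t)\|_2\simeq M^{1/2}\lambda,\qquad \|w(t)\|_2\simeq\lambda^{2-d/2},\qquad \int_{|x|\le C/\lambda}|u(t)|^2\ge(1-\theta)M. \tag{3}$$

Moreover:

(a) If $d=3$, then $T<\infty$ and $\lambda(t)\simeq \dfrac1{M(T-t)}$.

(b) If $d=2$, then $T=\infty$ and $c\Lambda e^{cMt}\le\lambda(t)\le C\Lambda e^{CMt}$.

Here $A\simeq B$ means $cB\le A\le CB$.

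The Schwartz data $(\beta Q_\Lambda,Q_\Lambda^2)$ have mass $\beta^2\Lambda^{2-d}M_Q$. So the theorem covers every mass $M>0$ for $d=3$, and every mass $M>M_Q$ for $d=2$.

**Theorem 2.** There is $\beta_1>1$ such that, for $d=2$ and $\beta\le\beta_1$, Theorem 1 holds without evenness. The ball in (3) is then centred at a point $x(t)$.

The threshold $\beta=1$ and the types of growth are sharp.

**Proposition 3.** (i) For $0<\beta<1$, the solution with data $(\beta Q_\Lambda,Q_\Lambda^2)$ is global and bounded in $H^1\times L^2$. For $d=2$, so is every solution with $M<M_Q$.

(ii) For $d=3$, every solution with $T<\infty$ satisfies $\|w(t)\|_2\ge c\,(M(T-t))^{-1/2}$ for $t$ near $T$. For $d=2$, every solution grows at most exponentially.

Global existence in $L^2\times L^2$ for $d=3$ is asserted in a concluding remark of [2], and an all-data global statement is quoted in [4, Theorem 1.1]. Theorem 1(a) shows that these statements fail in the focusing case. The natural iteration uses steps of length about $\|w\|_2^{-4}$, each of which can increase $\|w\|_2^2$ by a constant, so the total time can be finite. The small-data theorems of [4] are not contradicted.

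We do not treat non-even perturbations for $d=3$, the defocusing system, or $d=4$.

**Method.** The wave $u$ follows the ground state of $-\Delta-w(t)$ and thereby deepens its own well. This picture is familiar from supersonic collapse in the Zakharov system, where Yin [12] recently constructed blow-up solutions and left their stability open. We construct no self-similar profile. Instead there are two main steps.

1. The mass in the ground state is almost increasing (Section 3). This is a Raman-type transfer towards low energy. It gives an adiabatic estimate for infinite slow time, whereas the nonlinear adiabatic theorems [6, 9] for the Landau–Pekar equations concern bounded slow times.
2. The rescaled potential stays near a compact set of convex functions of $|x|^2$ (Section 4). Non-radial perturbations are controlled by a Liouville theorem, a strategy in the spirit of Martel and Merle.

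## 2. Preliminaries

We use the following facts from [2]. System (1) is locally well posed in $H^1\times L^2$, with an existence time depending only on the norm of the data. The mass is conserved. With $H_w=-\Delta-w$,

$$E=\langle H_wu,u\rangle+\tfrac12\|w\|_2^2\quad\text{satisfies}\quad E'=-\|w_t\|_2^2 .$$

Equivalently, $\frac d{dt}\langle H_wu,u\rangle=-\int w_t|u|^2$. Evenness is preserved, and $w\in C^1([0,T);X)$ if $w_0\in X$.

### Ground states

For real $w\in L^2$, the operator $H_w$ is self-adjoint on $H^2$, with essential spectrum $[0,\infty)$. Let $\mathcal O\subset L^2$ be the open set where it has negative spectrum. For $w\in\mathcal O$ we define:

- $-\lambda(w)^2$, the lowest eigenvalue, with $\lambda(w)>0$;
- $\phi_w>0$, the normalized ground state, and $Y(w)=\int\phi_w^4$;
- $R_w$, the inverse of $H_w+\lambda(w)^2$ on $\phi_w^\perp$, extended by $R_w\phi_w=0$.

By analytic perturbation theory, $\lambda(w)$, $\phi_w\in H^2$ and $R_w:L^2\to H^2$ depend smoothly on $w$. Their derivatives satisfy

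$$d(\lambda^2)[h]=\int h\phi_w^2,\qquad d\phi[h]=R_w(\phi_wh),\qquad d(\phi^2)[h]=L_wh:=2\phi_wR_w(\phi_wh).$$

Recall that $H^2$ embeds in the space $C^{1/2}$ of bounded Hölder functions.

Put $S_\lambda W=\lambda^2W(\lambda\,\cdot)$, so that $\|S_\lambda W\|_p=\lambda^{2-d/p}\|W\|_p$. Every $w\in\mathcal O$ equals $S_{\lambda(w)}W$ with $\lambda(W)=1$. For such $W$ and bounded Lipschitz $\chi$,

$$\|\chi\phi_W\|_{H^1}^2=\int(W\chi^2+|\nabla\chi|^2)\phi_W^2. \tag{4}$$

Take $\chi=1$ and use the sharp Sobolev inequality $\|f\|_{H^1}^2\ge\|Q\|_4^2\|f\|_4^2$. This gives Keller's inequality

$$\lambda(W)=1\quad\Longrightarrow\quad\|W\|_2^2\ge\|Q\|_4^4=2(d-1)M_Q. \tag{5}$$

Optimizing sequences for the Sobolev inequality are precompact up to translation [10]. Together with near-equality in Cauchy–Schwarz, this shows that near-equality in (5) forces $W$ to be $L^2$-close to a translate of $Q^2$.

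### A cone of potentials

Write $r=|x|$. Let $\mathcal C$ be the set of radial $V\in L^2$ that are convex functions of $r^2\in(0,\infty)$. It is a closed convex cone, invariant under dilations. Its elements are nonnegative and nonincreasing, so $V\le C\|V\|_2\,r^{-d/2}$.

**Lemma 4.** Let $V\in\mathcal O$ be radial and nonincreasing, and let $\phi=\phi_V$. Then $\phi'<0$ for $r>0$, and

$$\kappa:=\phi''-\phi'/r\ge(\lambda(V)^2-V)_+\,\phi .$$

Consequently $\phi^2\in\mathcal C$, and its second derivative in $r^2$ is at least $\phi'^2/(2r^2)$. In particular, $Q^2\in\mathcal C$.

*Proof.* Put $k=(V-\lambda^2)\phi=-\Delta\phi$. By the comparison principle $\phi$ decays exponentially, so $\int k=0$. The function $k$ changes sign once, from positive to negative. Hence its mean over the ball of radius $r$, which equals $-d\,\phi'(r)/r$, is positive.

Now $\kappa(r)$ equals this mean minus $k(r)$. If $V(r)<\lambda^2$, this gives $\kappa\ge-k$. Otherwise $k$ is nonincreasing on $(0,r]$, so $\kappa\ge0$. Finally, the second derivative of $\phi$ in $r^2$ is $\kappa/(4r^2)$. ∎

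**Lemma 5.** The following hold uniformly on $\mathcal C_N=\{V\in\mathcal C\cap\mathcal O:\|V\|_2\le N,\ \lambda(V)\ge\frac12\}$.

(a) The spectral gap above $-\lambda(V)^2$ is bounded below. Hence $\lambda,\phi,R$ and their first two derivatives are bounded on an $L^2$-neighbourhood of $\mathcal C_N$ of fixed radius.

(b) $\phi_V\le Ce^{-cr}$. Both $\phi_V$ and $-\phi_V'$ have positive lower bounds on compact subintervals of $(0,\infty)$.

(c) The functions $\phi_V^2$ and $L_Vh$, for $\|h\|_2\le1$, lie in a fixed compact subset of $X$.

(d) Given $\nu_1<1/M_Q$, there is $c>0$ such that $\|\phi_V^2-\nu V\|_2\ge c$ whenever $0\le\nu\le\nu_1$ and $|\lambda(V)-1|\le c$.

*Proof.* The $\phi_V$ are bounded in $H^2$, and $V\le1/8$ outside a fixed ball. The comparison principle gives the decay in (b).

By Helly's theorem, every sequence in $\mathcal C_N$ has a pointwise convergent subsequence. The bound $V\le Cr^{-d/2}$ upgrades this to convergence in $L^{7/4}+L^\infty$, hence as operators $H^1\to H^{-1}$. So the resolvents converge in norm and the limit lies in $\mathcal C_N$. The ground states converge in $H^1$ and, being radial and bounded in $H^2$, in $C^1_{\rm loc}(0,\infty)$. This proves (a) and, with Lemma 4, the rest of (b).

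The functions in (c) are bounded in $H^2$ and are $O(e^{-cr})$, which proves (c).

If (d) failed, a limit would satisfy $\lambda(V)=1$ and $\phi_V^2=\nu V$ with $\nu\le\nu_1$. Then $\nu>0$ and $\nu^{-1/2}\phi_V=Q$. So $\nu=1/M_Q$, a contradiction. ∎

**Lemma 6.** If $V\in\mathcal C$, $\lambda(V)=1$ and $\|V\|_2$ is large enough, then $Y(V)\ge c/\|V\|_2$.

*Proof.* We have $V(r_1)\le\frac12$ for $r_1=C\|V\|_2^{2/d}$. Let $j>1$ be the first Dirichlet eigenvalue of the unit ball. Testing with Dirichlet eigenfunctions of balls gives $V(r)\le1+j/r^2$.

Define $\alpha$ by $\alpha^4r_1^2=2j$. For large $\|V\|_2$ we have $\alpha<\frac12$. Put $r_0=\alpha r_1$, so that $V(r_0)\le1+\alpha^2/2$. We can write $(2r_0)^2=(1-b)r_0^2+br_1^2$ with $3\alpha^2\le b\le1$. Convexity gives

$$V(2r_0)\le1+\alpha^2/2-b/2\le1-\alpha^2.$$

Apply (4) with $\chi=\min\{1,(r/r_0-2)_+\}$. It yields $\int_{r>3r_0}\phi_V^2\le(\alpha r_0)^{-2}\le\frac12$. By Cauchy–Schwarz, $Y(V)\ge cr_0^{-d}\ge c/\|V\|_2$. ∎

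We now fix $N_0>\|Q^2\|_2+2$ so large that

$$V\in\mathcal C,\quad\lambda(V)=1,\quad\|V\|_2\ge N_0-1\quad\Longrightarrow\quad\|V\|_2^2\,Y(V)\ge100. \tag{6}$$

### Renormalized variables

For a solution of mass $M$ with $w(t)\in\mathcal O$, put

$$\lambda=\lambda(w(t)),\qquad W=S_\lambda^{-1}w,\qquad U=M^{-1/2}\lambda^{-d/2}u(t,\cdot/\lambda),$$

$$\epsilon=M\lambda^{d-4},\qquad \nu=M^{-1}\lambda^{2-d},\qquad \sigma=\int_0^t\frac{dt'}{\nu}.$$

We call $\sigma$ the slow time. The second equation of (1) becomes

$$S_\lambda^{-1}\partial_\sigma w=|U|^2-\nu W. \tag{7}$$

The mass outside the ground state and the excess energy are

$$n=1-|\langle U,\phi_W\rangle|^2,\qquad D=\langle(H_W+1)U,U\rangle\ge0.$$

If $\|W\|_2\le C$ and $D\le1$, then $\|U\|_{H^1}\le C$ and $|\partial_\sigma\log\lambda|\le C$. The component of $U$ orthogonal to $\phi_W$ has $L^2$ norm $\sqrt n$, so interpolation then gives

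$$\big\||U|^2-\phi_W^2\big\|_X\le Cn^{1/4}. \tag{8}$$

## 3. The ground state keeps its mass

**Proposition 7.** Let $\mathcal K\subset\mathcal C\cap X$ be compact in $X$, with $\lambda=1$ on $\mathcal K$. There are $\rho,n_0,\epsilon_0,C>0$ with the following property. Suppose that throughout $[0,t]$ we have $w\in\mathcal O$, some translate of $W$ is within $X$-distance $\rho$ of $\mathcal K$, and

$$n\le n_0,\qquad D\le1,\qquad\nu\le1/M_Q,\qquad\epsilon\le\epsilon_0.$$

Then

$$n(t)\le n(0)+C\int_0^{\sigma(t)}\epsilon^{1/6}\,d\sigma+C\sup_{[0,t]}\epsilon^{2/3}.$$

*Proof.* **Step 1: spectral bounds.** Let $\lambda(W)=1$ and $\operatorname{dist}_X(W,\mathcal K)\le\rho$, and drop the subscript $W$. We claim that for small $\rho$ there are uniform $\gamma,C>0$ with

$$\operatorname{spec}H\setminus\{-1\}\subset[-1+8\gamma,\infty), \tag{9}$$

$$\|f\|_2\le C\|\phi f\|_2\quad\text{for }f\in\operatorname{Ran}1_{(-\infty,-\gamma]}(H), \tag{10}$$

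$$\int_{\mathbb R}\|\phi\, e^{-isH}1_{(\gamma,\infty)}(H)f\|_2^2\,ds\le C\|f\|_2^2. \tag{11}$$

Compactness gives (9). It also reduces (10) and (11) to a neighbourhood of a single $V\in\mathcal K$.

For $f$ as in (10), we have $\|\nabla f\|_2^2+\gamma\|f\|_2^2\le\int W|f|^2$. Split $W$ into a fixed bounded compactly supported function and a remainder that is small in $L^2$. The remainder is absorbed on the left, and $\phi\ge c$ on the fixed support. This gives (10).

For (11), let $p=2(d+1)/(d+3)$. Ionescu and Schlag [7, Theorem 1.3 and Proposition 1.4] prove the following for real $V\in L^{(d+1)/2}$. The resolvent $(H_V-\zeta)^{-1}:L^p\to L^{p'}$ is bounded uniformly for $0<|\operatorname{Im}\zeta|\le1$ and $\operatorname{Re}\zeta$ in any compact subset of $(0,\infty)$ containing no eigenvalue.

Our $V$ is continuous away from $0$ and is $O(r^{-2d/(d+1)})=o(1/r)$. So it has no positive eigenvalue, by Kato's theorem [11, Theorem XIII.58]. By scaling, the free resolvent has norm $O((\operatorname{Re}\zeta)^{-1/(d+1)})$ for large $\operatorname{Re}\zeta$. Since $1/p-1/p'=2/(d+1)$, the resolvent identity extends the bound to all $\operatorname{Re}\zeta\ge\gamma$, and then to all $W$ near $V$ in $X$.

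Thus $\phi(H-\zeta)^{-1}\phi$ is uniformly bounded on $L^2$ for these $\zeta$. Kato's smoothing theorem [11, Theorem XIII.30] turns this into (11).

**Step 2: an averaging inequality.** Define

$$F(U,W)=2\int\phi_W\operatorname{Re}(\bar a\,R_WU)\,(|U|^2-\nu W),\qquad a=\int U\phi_W.$$

Let $W$ be as in Step 1 and $0\le\nu\le 1/M_Q$. Let $\|U_0\|_2=1$ and $|\langle U_0,\phi\rangle|^2\ge1-n_0$. We claim that for small $n_0$ and all $s_*\ge1$,

$$\int_0^{s_*}F(e^{-isH}U_0,W)\,ds\ge-C\sqrt{s_*}. \tag{12}$$

Put $A=H+1$. After a constant change of phase, $e^{-isH}U_0=e^{is}(a\phi+z)$, where $a\ge\frac12$, $z=e^{-isA}z(0)\perp\phi$ and $\|z\|_2^2\le n_0$. Then

$$\frac F{2a}=\int\phi\operatorname{Re}(Rz)\,(a^2\phi^2-\nu W)+\int\phi\operatorname{Re}(Rz)\,\big[2a\phi\operatorname{Re}z+|z|^2\big].$$

The first term has a bounded primitive, because $Rz=i\partial_sR^2z$.

In the second term, write $z=y+z_c$ with $z_c=1_{(\gamma,\infty)}(H)z$. The $A$-spectrum of $y$ lies in $[8\gamma,2]$, so $\|y\|_{H^2}\le C\sqrt{n_0}$. Replacing $z$ by $y$ in the bracket costs at most $C\|Rz\|_\infty\|\phi z_c\|_2$. Then replacing $Rz$ by $Ry$ costs at most $C\|\phi Rz_c\|_2$. By (11), both errors have time integral $O(\sqrt{s_*})$. It remains to bound from below the time integral of

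$$a\operatorname{Re}\langle\phi Ry,\phi y\rangle+a\operatorname{Re}\int\phi^2(Ry)\,y+\operatorname{Re}\int\phi\,(Ry)\,|y|^2. \tag{13}$$

Put $J=\int_0^{s_*}\|\phi y\|_2^2\,ds$, so $J\le Cs_*$. Let $\hat y(\xi)=\int_0^{s_*}e^{i\xi s}y(s)\,ds$. Then $\hat y(\xi)=k(\xi-A)y(0)$ with $|k(\xi)|\le2/|\xi|$. For any bounded Lipschitz function $m$, the spectral theorem therefore gives

$$\int_{\mathbb R}\|(m(A)-m(\xi))\hat y(\xi)\|_2^2\,d\xi\le C_m\int_{\mathbb R}\frac{\min(1,\xi^2)}{\xi^2}\,d\xi\le C_m. \tag{14}$$

By Plancherel's theorem it follows that

$$\int_0^{s_*}\|\phi\,m(A)y\|_2^2\,ds\le C_m(J+1). \tag{15}$$

*First term of (13).* We have $Ry=m(A)y$ for a bounded Lipschitz $m\ge\frac12$. By (14) and Plancherel's theorem, this term has time integral at least $J/4-C\sqrt{s_*}$.

*Second term.* This is the real part of a bounded function of $s$ whose time frequencies have modulus at least $16\gamma$. Such a function has a bounded primitive.

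*Third term.* Let $\vartheta$ equal $1$ on $(-\infty,-2\gamma]$, equal $0$ on $[-\gamma,\infty)$, and be linear in between. Put $y_1=\vartheta(H)y$ and $y_2=y-y_1$.

The $H$-spectrum of $y_2$ lies in $[-2\gamma,\gamma]$, so $|y_2|^2$ has time frequencies in $[-3\gamma,3\gamma]$. Hence the frequencies of $\int\phi(Ry)|y_2|^2$ have modulus at least $5\gamma$, and this function also has a bounded primitive. By (10),

$$\big\||y|^2-|y_2|^2\big\|_2\le(\|y\|_\infty+\|y_2\|_\infty)\|y_1\|_2\le C\sqrt{n_0}\,\|\phi y_1\|_2.$$

By (15), the rest of the third term has time integral at most $C\sqrt{n_0}\,(J+1)$ in modulus. Choosing $C\sqrt{n_0}\le\frac14$ proves (12).

**Step 3: freezing the potential.** Fix a time $t_1$, with parameters $\lambda_1,\epsilon_1,\nu_1$. Define $\tilde U,\tilde W$ like $U,W$, but with the fixed scale $\lambda_1$. In the time $s=\lambda_1^2(t-t_1)$,

$$i\tilde U_s=H_{\tilde W}\tilde U,\qquad \tilde W_s=\epsilon_1(|\tilde U|^2-\nu_1\tilde W).$$

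Since $\partial_s\phi_{\tilde W}=R_{\tilde W}(\phi_{\tilde W}\tilde W_s)$, we get $\partial_sn=-\epsilon_1F(\tilde U,\tilde W)$, with $\nu=\nu_1$ in $F$.

Consider the window $0\le s\le s_*=\epsilon_1^{-1/3}$. We have $d\sigma/ds=\epsilon_1(\lambda/\lambda_1)^{d-2}$ and $|\partial_\sigma\log\lambda|\le C$. So for small $\epsilon_0$, we have $\lambda\simeq\lambda_1$ and $d\sigma\simeq\epsilon_1ds$ on the window. Thus $\|\tilde U\|_{H^1}\le C$ and $\|\tilde W(s)-\tilde W(0)\|_2\le C\epsilon_1s_*$.

The difference $e(s)=\tilde U(s)-\exp(-isH_{\tilde W(0)})\tilde U(0)$ is bounded in $H^1$, and

$$\partial_s\|e\|_2^2\le2\|\tilde W(s)-\tilde W(0)\|_2\|\tilde U\|_4\|e\|_4\le C\epsilon_1s_*.$$

Hence $\|e\|_2\le C\epsilon_1^{1/6}$.

The functional $F$ is Lipschitz in $L^2\times L^2$ on the relevant set, because $\phi_WR_WU$ is Lipschitz with values in $L^2\cap L^\infty$. By (12), which is translation invariant, the increase of $n$ over a full window is at most

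$$C\epsilon_1s_*\big(s_*^{-1/2}+\epsilon_1^{1/6}\big)\le C\int_{\rm window}\epsilon^{1/6}\,d\sigma.$$

Divide $[0,t]$ into consecutive windows and sum. The last, incomplete window contributes at most $C\sup\epsilon^{2/3}$. ∎

## 4. The shape of the potential

Fix $\nu_0<1/M_Q$. Consider a number $M>0$ and an even curve $w\in C^1([0,t_1];X)$ in $\mathcal O$, and define $\lambda,W,\nu,\sigma$ as before. We call this a *$\delta$-trajectory* if

$$S_\lambda^{-1}\partial_\sigma w=\phi_W^2-\nu W+f,\qquad\|f\|_X\le\delta,\qquad\|W(0)-Q^2\|_X\le\delta,\qquad\nu(0)\le\nu_0.$$

**Proposition 8.** There are constants $c,C>0$ and a compact set $\mathcal K\subset\mathcal C\cap X$, depending only on $d$ and $\nu_0$, with the following properties. We have $Q^2\in\mathcal K$ and $\lambda=1$ on $\mathcal K$. For each $\rho>0$ and all sufficiently small $\delta$, every $\delta$-trajectory satisfies $\operatorname{dist}_X(W,\mathcal K)\le\rho$, $\nu<1/M_Q$, and

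$$c\,e^{c(\sigma-\sigma')}\le\frac{\lambda(\sigma)}{\lambda(\sigma')}\le e^{C(\sigma-\sigma')}\qquad(\sigma'\le\sigma). \tag{16}$$

*Proof.* Fix $\nu_1\in(\nu_0,1/M_Q)$. Unmarked distances are in $L^2$. We work on an initial interval where

$$\nu\le\nu_1,\qquad N:=\|W\|_2\le N_0,\qquad\operatorname{dist}(W,\mathcal C)\le\sqrt\delta. \tag{17}$$

These inequalities are strict at $\sigma=0$. We show that for small $\delta$ none can become an equality.

Let $V(\sigma)$ be the point of $\mathcal C$ nearest to $W(\sigma)$. It depends continuously on $\sigma$. Also $\|V\|_2\le N_0$ and $\lambda(V)=1+O(\sqrt\delta)$, so Lemma 5 applies.

**Step 1: growth, and the first two bounds.** Put $B=\phi_W^2-\nu W$. By Lemma 5(d), $\|B\|_2\ge c$. Also

$$\partial_\sigma\log\lambda=\tfrac12\langle\phi_W^2,B+f\rangle=O(1).$$

Define

$$\mathcal E=M\lambda^2-\tfrac12\|w\|_2^2+(d-2)\frac{M_Q^2}M=M\lambda^2\Big(1-\tfrac\nu2N^2+(d-2)\nu^2M_Q^2\Big).$$

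Differentiation and (5) give

$$\partial_\sigma\mathcal E=M\lambda^2\langle B,B+f\rangle\ge cM\lambda^2,\qquad\mathcal E\le M\lambda^2(1-\nu M_Q)^{d-1}. \tag{18}$$

At $\sigma=0$ the second inequality is an equality up to $O(\delta)M\lambda^2$, so $\mathcal E(0)\ge cM\lambda(0)^2$. Integrating the first inequality over $[\sigma-1,\sigma]$, or using the initial bound when $\sigma\le1$, gives $\mathcal E\simeq M\lambda^2$. Since $\partial_\sigma\mathcal E\ge c\,\mathcal E$, (16) follows.

For $d=2$, $\nu$ is constant. For $d=3$, we have $M\lambda=1/\nu$, so (18) gives

$$1/\nu-M_Q\ge\sqrt{M\mathcal E(0)}\ge(1-C\delta)(1/\nu_0-M_Q).$$

In both cases $\nu<\nu_1$.

Next, $\mathcal E>0$ gives $\nu N^2\le4$. Put $Y=Y(W)$ and $I=\int W\phi_W^2\le N\sqrt Y$. Then $\nu I\le2\sqrt{\nu Y}\le2\nu+Y/2$. Since $\frac14\le1-\frac d4\le\frac12$,

$$\partial_\sigma\log N=\frac I{N^2}-\nu-\Big(1-\frac d4\Big)(Y-\nu I)+O(\delta)\le\frac{\sqrt Y}N-\frac Y8+C\delta.$$

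If $N=N_0$, then (6), applied to $S_{\lambda(V)}^{-1}V$, gives $N\sqrt Y\ge9$. The right side is then negative for small $\delta$. So $N$ cannot reach $N_0$.

**Step 2: compactness.** Let

$$\Gamma(\sigma,\sigma')=\exp\Big(-\int_{\sigma'}^\sigma\nu\Big)\,S_{\lambda(\sigma')/\lambda(\sigma)}.$$

This operator preserves $\mathcal C$. By (16), its norm on $L^2$ and on $X$ is at most $Ce^{-c(\sigma-\sigma')}$. Duhamel's formula reads

$$W(\sigma)=\Gamma(\sigma,0)W(0)+\int_0^\sigma\Gamma(\sigma,\sigma')(\phi_W^2+f)(\sigma')\,d\sigma'. \tag{19}$$

We use the following observation twice. If $g_0$ and $g(\sigma')$ lie in a fixed compact subset of $X$, then the curves

$$\Gamma(\sigma,0)g_0+\int_0^\sigma\Gamma(\sigma,\sigma')g(\sigma')\,d\sigma'$$

lie in a fixed compact set and are equicontinuous. Indeed, the contribution of $\sigma-\sigma'>b$ is $O(e^{-cb})$, the remaining dilation factors lie in a compact subset of $(0,\infty)$, and dilations are strongly continuous.

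By (19) and Lemma 5(a), $W$ is within $C\sqrt\delta$ in $X$ of the curve given by $g_0=Q^2$ and $g=\phi_V^2$. By Lemmas 4 and 5(c), this curve lies in a fixed compact set $\mathcal K_0\subset\mathcal C\cap X$. Put $\mathcal K=\{V\in\mathcal K_0:\inf\operatorname{spec}H_V=-1\}$. The bottom of the spectrum is continuous, so $\operatorname{dist}_X(W,\mathcal K)\to0$ uniformly as $\delta\to0$.

It remains to improve the last bound in (17).

**Step 3: the radial part.** Let $P$ denote averaging over spheres. We claim that, uniformly,

$$\operatorname{dist}(PW,\mathcal C)=o(\sqrt\delta). \tag{20}$$

By Lemma 5(a),

$$\phi_W^2=\phi_V^2+L_V(W-V)+O_{L^2}(\delta). \tag{21}$$

Fix $\alpha>0$. By Lemma 5(c), $\delta^{-1/2}PL_V(W-V)$ is within $\alpha$ of one of finitely many fixed radial functions $\psi\in C_c^\infty(\mathbb R^d\setminus\{0\})$. By Lemmas 4 and 5(b), $\phi_V^2$ is uniformly strictly convex in $r^2$ on their supports. So $\phi_V^2+\sqrt\delta\,\psi\in\mathcal C$ for small $\delta$.

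Thus $\operatorname{dist}(P\phi_W^2,\mathcal C)=o(\sqrt\delta)$. Since $\mathcal C$ is a closed convex cone preserved by $\Gamma$, (19) gives (20).

**Step 4: the non-radial part.** Suppose there are $\delta_k$-trajectories, with $\delta_k\to0$, for which the last inequality in (17) first becomes an equality at $\sigma_k$. Put $h_k=\delta_k^{-1/2}(1-P)W_k$. We have

$$\operatorname{dist}(W,\mathcal C)^2=\operatorname{dist}(PW,\mathcal C)^2+\|(1-P)W\|_2^2.$$

So $\|h_k\|_2\le1$ on $[0,\sigma_k]$, and (20) gives $\|h_k(\sigma_k)\|_2\to1$. Since $L_V$ commutes with $P$, (19) and (21) give

$$h_k(\sigma)=\int_0^\sigma\Gamma_k(\sigma,\sigma')\,(L_{V_k}h_k)(\sigma')\,d\sigma'+O_{L^2}(\sqrt{\delta_k}).$$

Gronwall's inequality forces $\sigma_k\to\infty$.

Shift $\sigma_k$ to $0$, and divide $\lambda_k$ by its value there. The functions $\log\lambda_k$ and $\nu_k$ are uniformly Lipschitz. By the observation in Step 2 and Arzelà–Ascoli, a subsequence of $(\lambda_k,\nu_k,V_k,h_k)$ converges locally uniformly on $(-\infty,0]$, with the last two components converging in $L^2$. The limit satisfies (16), $0\le\nu\le\nu_1$, and

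$$V(\sigma)=\int_{-\infty}^\sigma\Gamma(\sigma,\sigma')\,\phi_{V(\sigma')}^2\,d\sigma',\qquad h(\sigma)=\int_{-\infty}^\sigma\Gamma(\sigma,\sigma')\,(L_Vh)(\sigma')\,d\sigma'. \tag{22}$$

Here $V(\sigma)\in\mathcal C_{N_0}$ and $\lambda(V(\sigma))=1$. The function $h$ is even, $Ph=0$, and $\|h(\sigma)\|_2\le1=\|h(0)\|_2$. This contradicts the next lemma. ∎

**Lemma 9 (Liouville theorem).** For such $V$ and $\Gamma$, every bounded continuous $L^2$-valued solution $h$ of (22) that is even and satisfies $Ph=0$ vanishes.

*Proof.* We compare $h$ with $g=-r\partial_rV$. Write $\phi=\phi_{V(\sigma)}$. All constants are uniform in $\sigma$.

*Pointwise bounds.* The functions $\phi^2$ and $L_Vh$ are bounded in $H^2\subset C^{1/2}$. The norm of $\Gamma(\sigma,\sigma')$ on $C^{1/2}$ decays exponentially, so $V$ and $h$ are bounded in $C^{1/2}$.

Put $\zeta=R_V(\phi h)$. Since $\phi h\perp\phi$, it solves $(H_V+1)\zeta=\phi h$. By Schauder estimates, $\phi$ and $\zeta$ are bounded in $C^{2,1/2}$, and the first two derivatives of $\phi$ decay exponentially.

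Since $\zeta$ is even and $P\zeta=0$, we have $\zeta(0)=0$ and $\nabla\zeta(0)=0$. Thus $|\zeta|\le Cr^2$. Also $|\phi'|\le Cr$. Therefore

$$|L_Vh|+|r\partial_r\phi^2|\le Cr^2e^{-cr}.$$

Let $e_j=r^21_{r\le2^j}$, and define

$$\omega(\sigma)=\int_{-\infty}^\sigma\Gamma(\sigma,\sigma')e_0\,d\sigma',$$

which is positive for $r>0$. By (16) there is $b$ with $\lambda(\sigma'-b)\le\lambda(\sigma')/2$ for all $\sigma'$. Using (16) again, $e_j\le C^j\,\Gamma(\sigma',\sigma'-jb)e_0$. Hence $\int_{-\infty}^\sigma\Gamma(\sigma,\sigma')e_j\,d\sigma'\le C^j\omega(\sigma)$.

Now $r^2e^{-cr}\le e_0+\sum_{j\ge1}\exp(-c2^{j-1})\,e_j$, and $r\partial_r$ commutes with $\Gamma$. So (22) gives

$$g=\int_{-\infty}^\sigma\Gamma(\sigma,\sigma')(-r\partial_r\phi^2)\,d\sigma',\qquad0\le g\le C\omega,\qquad|h|\le C\omega. \tag{23}$$

*Reduction to degree two.* For $\ell\ge1$, let $G_\ell$ be the inverse of

$$A_\ell=-\partial_r^2-\frac{d-1}r\partial_r+\frac{\ell(\ell+d-2)}{r^2}+1-V,$$

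which is the action of $H_V+1$ on spherical harmonics of degree $\ell$. The free heat kernels in these sectors are positive and decrease with $\ell$. By the Trotter formula, the kernels satisfy $0\le G_\ell\le G_2$ for $\ell\ge2$. Likewise $G_2$ dominates the corresponding kernel for $V=0$.

The function $h$ contains only degrees $\ell\ge2$. Put $[h](r)=\|h(r\,\cdot)\|_{L^2(\mathbb S^{d-1})}$. Minkowski's inequality gives

$$[h]\le\mathcal T[h],\qquad\text{where}\quad(\mathcal Tk)(\sigma)=\int_{-\infty}^\sigma\Gamma(\sigma,\sigma')\big(2\phi\,G_2(\phi k)\big)(\sigma')\,d\sigma'. \tag{24}$$

The operator $\mathcal T$ preserves order.

*A strict supersolution.* Differentiating $\Delta\phi=(1-V)\phi$ gives

$$A_2(-r\phi')=\phi g+2\kappa,$$

with $\kappa\ge0$ as in Lemma 4. The function $r\phi'$ lies in the domain of $A_2$. Indeed, its product with a spherical harmonic of degree two has the form $\mathsf Bx\cdot\nabla\phi$ for a matrix $\mathsf B$, and this function and its Laplacian are in $L^2$. Therefore

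$$2\phi\,G_2(\phi g)=-r\partial_r\phi^2-4\phi\,G_2\kappa.$$

Choose a fixed $r_1\ge1$ with $V\le\frac12$ for $r\ge r_1$. By Lemmas 4 and 5(b), $\kappa\ge c$ on $[r_1,r_1+1]$. For $r<r'$, the free degree-two kernel is $(rr')^{1-d/2}I_{1+d/2}(r)K_{1+d/2}(r')$, in terms of modified Bessel functions. Since $r^{1-d/2}I_{1+d/2}(r)\ge cr^2$, it follows that $\phi\,G_2\kappa\ge c\,e_0$.

Integrating and using (23), we obtain

$$0\le\mathcal Tg\le g-c\,\omega\le(1-c')g\qquad\text{for some }c'>0.$$

In particular $g\ge c\,\omega$, so $m=\sup_{\sigma\le0,\,r>0}[h]/g$ is finite. By (24), $[h]\le m\,\mathcal Tg\le(1-c')m\,g$. Hence $m=0$. ∎

## 5. Proofs of the main results

### Proof of Theorem 1

Choose the constants in the following order.

1. Put $\nu_0=1/(\beta_0M_Q)$, and take $\mathcal K$ from Proposition 8.
2. Take $\rho,n_0,\epsilon_0$ from Proposition 7, with $\rho$ also small in terms of $\theta$.
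3. Take $\delta$ so that Proposition 8 holds with $\rho/2$.
4. Take $n_*\le n_0$ small in terms of all these constants.
5. Take $\eta$ small.

As $\eta\to0$, condition (2) gives, uniformly in $\beta$ and $\Lambda$,

$$\lambda(0)/\Lambda\to1,\qquad W(0)\to Q^2\text{ in }X,\qquad U(0)\to Q/\|Q\|_2=\phi_{Q^2}\text{ in }H^1.$$

Also $M=(1+o(1))\beta^2\Lambda^{2-d}M_Q$. Hence $n(0)\to0$, $D(0)\to0$, $\nu(0)\le\nu_0$ and $\epsilon(0)\le C\eta^2$.

Consider an initial interval on which $w\in\mathcal O$ and

$$\operatorname{dist}_X(W,\mathcal K)\le\rho,\qquad n\le n_*,\qquad D\le1. \tag{25}$$

We improve all three bounds.

By (7) and (8), $w$ is a $\delta$-trajectory with $f=|U|^2-\phi_W^2$. Proposition 8 gives $\operatorname{dist}_X(W,\mathcal K)\le\rho/2$, $\nu<1/M_Q$ and (16). In particular $\lambda\ge c\lambda(0)$, so $w$ cannot leave $\mathcal O$.

By (16), $\epsilon\le C\eta^2e^{-c\sigma}$. Proposition 7 then gives

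$$n\le n(0)+C\eta^{1/3}\le n_*/2.$$

Finally, $\lambda^2D=\lambda^2+M^{-1}\langle H_wu,u\rangle$. The energy identity and (8) give

$$\partial_\sigma(\lambda^2D)=-\lambda^2\int(|U|^2-\nu W)f\le C\lambda^2n_*^{1/4}.$$

By (16), $D\le CD(0)+Cn_*^{1/4}\le\frac12$.

So (25) and (16) hold on all of $[0,T)$.

The function $\phi_W$ is within $C\rho$ of a fixed compact subset of $L^2$, and $U$ is within $\sqrt{n_*}$ of a multiple of $\phi_W$. So a fixed ball contains at least $1-\theta$ of the mass of $U$. This also gives $\|\nabla U\|_2\ge c$, by the Hölder and Gagliardo–Nirenberg inequalities. Together with $\|U\|_{H^1}\le C$ and $\|W\|_2\simeq1$, this proves (3).

If $\sigma$ stayed bounded on $[0,T)$, then $\lambda$ would be bounded and $T=\int\nu\,d\sigma$ would be finite. By (3) the solution would extend past $T$. So $\sigma\to\infty$ as $t\to T$.

For $d=2$ we have $\sigma=Mt$, and (16) gives (b). For $d=3$, (16) gives

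$$T-t=\int_{\sigma(t)}^\infty\frac{d\sigma'}{M\lambda(\sigma')}\simeq\frac1{M\lambda(t)},$$

which is (a). ∎

### Proof of Theorem 2

Here the energy replaces Proposition 8. Take $\rho$ from Proposition 7 with $\mathcal K=\{Q^2\}$.

For small $\eta$ we have $E(0)=\Lambda^2\big((1-\beta^2)M_Q+o(1)\big)\le-c\Lambda^2$. Since $E$ is nonincreasing, $w\in\mathcal O$ for all times, and

$$-E=M\lambda^2\Big(1-D-\frac{\|W\|_2^2}{2M}\Big)\ge c\Lambda^2.$$

Thus $D\le1$, $\|W\|_2^2\le2M$ and $M\lambda^2\ge-E\ge c\Lambda^2$. By near-equality in (5), a translate of $W$ is as close to $Q^2$ in $L^2$ as we wish, provided $\beta_1$ is close to $1$.

In two dimensions $S_\lambda$ is an isometry of $L^1$. The formula $w(t)=e^{-t}w_0+\int_0^te^{t'-t}|u|^2dt'$ therefore writes $W$ as a function of $L^1$ norm at most $M$, plus an error of size $C\eta$ in $X$. By interpolation between $L^1$ and $L^2$, the translate of $W$ is within $\rho$ of $Q^2$ in $X$.

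We claim that $\|M\phi_W^2-W\|_2\ge c$ for all $W$ this close to $Q^2$ with $\lambda(W)=1$, and all $M$ in our range. Such $W$ are small in $L^2$ outside a fixed ball. Applying (4) with $\chi$ vanishing on larger and larger balls shows that the $\phi_W$ are uniformly small at infinity in $L^2$. They are also bounded in $H^2$, hence precompact in $L^2\cap L^6$. If the claim failed, a limit would satisfy

$$-\Delta\phi+\phi=M\phi^3,\qquad\phi\ge0,\qquad\|\phi\|_2=1.$$

This forces $M=M_Q$, whereas $M\ge\beta_0M_Q$.

Choose $n_*\le n_0$ small. As long as $n\le n_*$, the claim and (8) give

$$-E'=\lambda^2\big\|M|U|^2-W\big\|_2^2\ge c\lambda^2\ge c\,(-E).$$

So $\lambda\ge c\Lambda e^{ct}$ and $\epsilon\le C\eta^2e^{-ct}$. For small $\eta$, Proposition 7 gives $n\le n_*/2$, so these bounds hold for all time. The upper bound on $\lambda$ follows from $|\partial_\sigma\log\lambda|\le C$, and (3) follows as before. ∎

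### Proof of Proposition 3

The monotonicity of $E$ and the Gagliardo–Nirenberg inequality give

$$\|\nabla u\|_2^2\le2|E(0)|+CM\|w\|_2^{4/(4-d)}. \tag{26}$$

So it suffices to control $\|w\|_2$.

(i) For $d=2$, (5) gives $E\ge\frac12(1-M/M_Q)\|w\|_2^2$, which bounds $\|w\|_2$ when $M<M_Q$.

For $d=3$, put $q=M\|w\|_2^2/(4M_Q)$. Then (5) gives $ME\ge2M_Qq-q^2$. At $t=0$ equality holds, and $q(0)=\beta^2M_Q<M_Q$. Since $E$ is nonincreasing, continuity gives $q(t)\le q(0)$.

(ii) By (26),

$$\frac d{dt}\|w\|_2\le\|u\|_4^2\le C_0+CM\|w\|_2^{d/(4-d)},$$

where only $C_0$ depends on the data. For $d=2$ this gives at most exponential growth. For $d=3$ and $T<\infty$, we have $\|w\|_2\to\infty$. Hence $\frac d{dt}\|w\|_2^{-2}\ge-CM$ near $T$, and integrating from $t$ to $T$ gives the claim. ∎
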